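\documentclass[11pt]{article}
\title{Coloring graphs that exclude six-edge paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}{}[section]
\newcommand{\sm}{\smallsetminus}
\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that there is a constant $d$ such that every graph with no induced six-edge path has chromatic number at most the $d$-th power of its clique number. A polynomial bound was previously known for four-edge paths, and was open for five-edge paths.
\end{abstract}

\section{Introduction}

Our graphs are finite, with no loops or parallel edges. We write $P_t$ for the path with $t$ vertices, so that $P_7$ is the {\em six-edge path}, and $\overline{G}$ for the complement of $G$. A graph is {\em $H$-free} if none of its induced subgraphs is isomorphic to $H$. Our aim is to bound the chromatic number of $P_7$-free graphs.

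Some notation is needed first. A graph $G$ has vertex-set $V_G$, chromatic number $\chi(G)$, and clique number $\omega(G)$. A vertex outside a set $X \subseteq V_G$ is {\em complete} to $X$ if it is adjacent to all of $X$, {\em anti-complete} to $X$ if it has no neighbor in $X$, and {\em mixed} on $X$ otherwise. A non-empty set on which no vertex is mixed is {\em homogeneous}.

Gy\'arf\'as \cite{Gyarfas} showed that $P_t$-free graphs satisfy $\chi \le (t-1)^{\omega-1}$, and asked for the true order of magnitude when $t=5$. Whether there is a polynomial bound for every $t$ was asked in \cite{ELMM}. For graphs that are both $P_5$-free and $\overline{P_5}$-free, the answer comes from structure theory. Fouquet \cite{Fouquet} decomposed these graphs along homogeneous sets, which led to a quadratic bound \cite{FGMT}, and Chudnovsky, Maceli, and Penev \cite{CMP} later described them completely. For all $P_5$-free graphs, a quasi-polynomial bound was obtained in \cite{SSS}, and Nguyen recently proved the following.

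\begin{theorem} \cite{NguyenP5} \label{P5}
There is a constant $d$ such that $\chi(G) \le \omega(G)^d$ for every $P_5$-free graph $G$.
\end{theorem}

The question has remained open for every $t \ge 6$ (see \cite{Oum}). For $t=6$, Huang, Zhou, and Zhou \cite{HZZ6} have given a quasi-polynomial bound. For $t=7$, the bounds that we know of in the literature are exponential \cite{GHM,Oum}. We settle both of these cases.

\begin{theorem} \label{main-intro}
There is a constant $d$ such that $\chi(G) \le \omega(G)^d$ for every $P_7$-free graph $G$.
\end{theorem}

Apart from the minimax theorem, the only result that we use without proof is the Erd\H{o}s--Hajnal property of $P_7$. It was recently established for all paths by Huang, Zhou, and Zhou, and independently by Nguyen.

\begin{theorem} \cite{HZZ,NguyenEH} \label{EH}
There is an integer $b \ge 3$ such that for all integers $k \ge 2$, every $P_7$-free graph with at least $k^b$ vertices has a clique or a stable set of size $k$.
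\end{theorem}

Our starting point is an observation used in both \cite{CMP} and \cite{NguyenP5}: in a $P_5$-free graph, no vertex is mixed on two disjoint connected sets with no edges between them. In a $P_7$-free graph, a vertex may be mixed on both sets. However, in one of the two, its non-neighbors form homogeneous sets with no edges between them. We show that non-neighbors of this kind do little to prevent two cliques from being joined (see \ref{join}).

As in \cite{NguyenP5}, we treat separately the case in which there are many pairs of sets of large chromatic number with no edges between them, and the case in which the graph is dense. In the first case, the clique number need not drop when we pass to a large subset. We therefore introduce five more parameters, which count cliques near induced paths, and prove that one of the six drops. The second case needs an averaging argument that is available only for the fractional chromatic number $\chi^*$. For this reason, we bound $\chi^*$ in terms of $\omega$, and then $\chi$ in terms of $\chi^*$ and $\omega$.

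Here is the plan of the paper. Section \ref{section:def} collects definitions. In section \ref{section:blockades}, we derive from \ref{EH} a version for chromatic number (see \ref{blockade}). Section \ref{section:shallow} concerns homogeneous sets and the joining of cliques. Sections \ref{section:tight} and \ref{section:dense} handle the two cases described above, and in section \ref{section:main} we deduce \ref{main-intro}.

\section{Definitions} \label{section:def}

From now on, $G$ is a $P_7$-free graph, and sets of vertices are subsets of $V_G$. No constant depends on $G$. We write $N(v)$ for the set of neighbors of $v$, and $N(F) = \bigcup_{v \in F} N(v)$. Two disjoint sets are {\em complete} if all edges between them are present, and {\em anti-complete} if none is. We identify a set with the subgraph that it induces when we speak of its connectivity, components, clique number, or chromatic number. Its {\em anti-components} are its components in $\overline{G}$.

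A {\em fractional coloring} of $X$ gives non-negative weights to stable sets so that each vertex of $X$ lies in sets of total weight at least one. The least possible total weight is $\chi^*(X)$; thus $\omega(X) \le \chi^*(X) \le \chi(X)$. The letter $\mu$ stands for one of $\chi$ and $\chi^*$, and statements about $\mu$ hold for either choice unless we specify one. We use the following facts freely:
\begin{itemize}
\item $\mu$ is monotone and subadditive, $\mu(\emptyset)=0$, and $\mu(\{v\})=1$;
\item if $X$ is anti-complete to $Y$, then $\mu(X \cup Y) = \max\{\mu(X),\mu(Y)\}$;
\item if $X$ is complete to $Y$, then $\mu(X \cup Y) = \mu(X)+\mu(Y)$.
\end{itemize}

A vertex $v \notin X$ is {\em $x$-dense} to $X$ if $\mu(X \sm N(v)) \le x\mu(X)$. The set $X$ is {\em $x$-good} for a set $U$ disjoint from it if each vertex of $U$ is anti-complete or $x$-dense to $X$. A non-empty set $S \subseteq X$ is {\em homogeneous in $X$} if no vertex of $X \sm S$ is mixed on $S$. A non-empty set $X$ is {\em $x$-prime} if $\mu(S) \le x\mu(X)$ for every set $S \ne X$ that is homogeneous in $X$.

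We recall three standard facts about homogeneous sets in $X$. The union of two that intersect is homogeneous in $X$. Two that are disjoint are complete or anti-complete. Finally, a set that is homogeneous in one of them is homogeneous in $X$. We also need the following.

\begin{theorem} \label{overlap}
Let $D$ and $D'$ be connected homogeneous sets in $X$ that intersect, and suppose that neither includes the other. Then $D \sm D'$ is complete to $D'$.
\end{theorem}
\begin{proof}
As $D'$ is connected, some $a \in D' \sm D$ has a neighbor in $D \cap D'$, and so $a$ is complete to $D$. Every vertex of $D \sm D'$ therefore has a neighbor in $D'$, and is complete to $D'$.
\end{proof}

An {\em $\ell$-arm at $v$} is an induced path $v-p_1-\dots-p_\ell$. It is {\em in $X$} if $p_1,\dots,p_\ell \in X$. Note that $G$ has no $6$-arms. A vertex $v \notin X$ is {\em shallow} on $X$ if there is no $3$-arm at $v$ in $X$. In that case, $v$ is shallow on all subsets of $X$ as well.

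\begin{theorem} \label{shallow}
The following hold:
\begin{itemize}
\item[(a)] if $X$ is anti-complete to $Y$, then each $v \notin X \cup Y$ is shallow on $X$ or on $Y$;
\item[(b)] if $v$ is shallow on $X$, then each component of $X \sm N(v)$ is homogeneous in $X$;
\item[(c)] if $v$ is shallow on an $x$-prime set $X$ and has a neighbor in $X$, then $v$ is $x$-dense to $X$.
\end{itemize}
\end{theorem}
\begin{proof}
Two $3$-arms at $v$, one in $X$ and one in $Y$, would form a $P_7$. This proves (a). For (b), suppose that $u \in X$ is mixed on a component $D$ of $X \sm N(v)$. Then $u \in N(v)$, and $D$ has an edge $pp'$ with $u$ adjacent to $p$ but not to $p'$. Now $v-u-p-p'$ is a $3$-arm in $X$, a contradiction. Part (c) follows from (b).
\end{proof}

\section{Blockades} \label{section:blockades}

A {\em blockade} is a sequence $(B_1,\dots,B_n)$ of disjoint non-empty sets, called its {\em blocks}. Its {\em length} is $n$, and its {\em width} is $\min_i \mu(B_i)$. It is {\em $x$-pure} if for all $i<j$, either $B_i$ is anti-complete to $B_j$, or every vertex of $B_j$ is $x$-dense to $B_i$. It is {\em anti-complete} if the first alternative always holds, and {\em $x$-dense} if the second always holds. A non-empty set $X$ is {\em $(k,x,C)$-divisible} if it includes an $x$-pure blockade of some length $n \ge k$ and of width at least $\max\{1/n,x\}^C \mu(X)$.

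In this section, we find long pure blockades and then apply \ref{EH} to them. When sets are measured by cardinality, such blockades were found in \cite{NSS} for $P_5$, and in \cite{NguyenEH} for all paths. We follow the same outline, which relies on the path argument of \cite{Gyarfas} and the ``combs'' of \cite{CSSS}, but we have to do without counting. The first lemma is a form of the layout argument of \cite{NSS}.

\begin{theorem} \label{refine}
Let $C \ge 1$, let $k \ge 2$ be an integer, let $0<x \le 1/k$, and put $x'=x^{2C+1}$. Suppose that $X \neq \emptyset$ and that every $Y \subseteq X$ with $\mu(Y) \ge k^{-C}\mu(X)$ is $(2,x',C)$-divisible. Then $X$ is $(k,x,2C(C+1))$-divisible.
\end{theorem}
\begin{proof}
Rescale $\mu$ so that $\mu(X)=1$. Take a longest blockade $(B_1,\dots,B_r)$ in $X$ with the following properties, all of which hold for $(X)$:
\begin{itemize}
\item its width is at least $k^{-2C}$, and $\sum_i \mu(B_i)^{1/C} \ge 1$;
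\item for $i<j$, either $B_i$ is anti-complete to $B_j$, or $\mu(B_i \sm N(v)) \le x'$ for all $v \in B_j$.
\end{itemize}
It is $x$-pure because $x' \le xk^{-2C}$, and so we are done if $r \ge k$. Otherwise, some block $Y$ has $\mu(Y) \ge k^{-C}$. Then $Y$ includes an $x'$-pure blockade of length $n \ge 2$ and width at least $\max\{1/n,x'\}^C\mu(Y)$. If $n<k$, then putting its blocks in the place of $Y$ contradicts the maximality of $r$. Hence $n \ge k$. With $a=\max\{1/n,x\} \le 1/k$, the width of this blockade is at least $a^{C(2C+1)}a^C$, as required.
\end{proof}

\begin{theorem} \label{good}
For each integer $\ell \ge 0$, there exists $C_\ell \ge 1$ with the following property. Let $0<x \le 1/2$, let $X \ne \emptyset$ and $U$ be disjoint, and suppose that there is no $(\ell+1)$-arm in $X$ at a vertex of $U$. Then either $X$ is $(2,x,C_\ell)$-divisible, or some $S \subseteq X$ with $\mu(S) \ge 2^{-C_\ell}\mu(X)$ is $x$-good for $U$.
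\end{theorem}
\begin{proof}
For $\ell=0$, take $C_0=1$ and $S=X$. Let $\ell \ge 1$, and use induction. Put $C=C_{\ell-1}$, $C'=2C(C+1)$, and $C_\ell=3C'+40$, and rescale $\mu$ so that $\mu(X)=1$. Observe that if some vertex of $U$ is adjacent to $v \in X$ and anti-complete to $B \subseteq X$, then there is no $\ell$-arm at $v$ in $B$.

Among the sets $Y=X \sm N(F)$ with $F \subseteq U$ and $\mu(Y) \ge 1/2$, choose a minimal one. Let $U'$ be the set of vertices of $U$ with a neighbor in $Y$.

Suppose first that for some $u \in U'$, the set $B=Y \sm N(u)$ has $\mu(B)>2^{-40}$. By minimality, $\mu(B)<1/2$, and so $A=X \sm B$ has $\mu(A)>1/2$. By the observation, we may apply the induction hypothesis with $B$ and $A$ in place of $X$ and $U$. If $B$ is $(2,x,C)$-divisible, then we are done. Otherwise, some $S \subseteq B$ with $\mu(S) \ge 2^{-C-40}$ is $x$-good for $A$. There is a set $A' \subseteq A$ with $\mu(A') \ge 1/4$ whose vertices are all anti-complete or all $x$-dense to $S$. The blockade $(S,A')$ then shows that $X$ is $(2,x,C_\ell)$-divisible.

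So we may assume that $\mu(Y \sm N(u)) \le z$ for all $u \in U'$, where $z=2^{-40}$. Keeping $U'$ fixed, repeat the following step for as long as it is possible and $z>x/4$: delete from $Y$ a set $R$ with $\mu(R) \le z^{1/2}$ so that afterwards $\mu(Y \sm N(u)) \le z^2$ for all $u \in U'$, and replace $z$ by $z^2$. At the end, $\mu(Y) \ge 1/4$. If $z \le x/4$, then $Y$ is $x$-good for $U$. Assume, then, that $z>x/4$ and that no further step is possible. The number $n=z^{-1/10}$ is an integer, $n \ge 16$, and $x \le 1/n$. Write $M_u=Y \sm N(u)$.

We claim that there exist $u_1,\dots,u_n \in U'$ such that each of the sets $T_i=M_{u_i} \sm \bigcup_{j \ne i}M_{u_j}$ has $\mu(T_i)>z^3$. Assume not. Say that a list $L$ of vertices of $U'$ {\em covers} $u \in U'$ if $\mu(M_u \sm \bigcup_{v \in L}M_v) \le z^3$. In any list, fewer than $n$ entries fail to be covered by the list of the other entries. Given a probability distribution on $U'$ and an integer $r \geq 1$, apply this to $r+1$ independent samples. By symmetry, some list of length $r$ covers a random vertex with probability at least $1-n/r$.

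Taking $r=2n$ and using the minimax theorem, we obtain a random list $L$ of length $2n$ that covers each fixed $u \in U'$ with probability at least $1/2$. Next, take $r=8n^2$ and the distribution of a uniformly chosen entry of $L$. We obtain a fixed list $L^*$ of length $8n^2$ that covers all entries of $L$ with probability at least $3/4$. Thus, each $u \in U'$ is covered by some list of length $2n$ whose entries are all covered by $L^*$. The set $R=\bigcup_{v \in L^*}M_v$ therefore satisfies $\mu(M_u \sm R) \le (2n+1)z^3 \le z^2$ for all $u \in U'$. Also, $\mu(R) \le 8n^2z \le z^{1/2}$. A further step is thus possible, and this contradiction proves the claim.

The vertex $u_i$ is anti-complete to $T_i$ and complete to $U_i=\bigcup_{j \ne i}T_j$. Hence there is no $\ell$-arm in $T_i$ at a vertex of $U_i$. Put $y=x/(2n)$. Suppose that some $T_i$ is $(n,y,C')$-divisible, by a blockade of length $n' \ge n$. With $a=\max\{1/n',x\} \le 1/n$, we have $z^3 \ge a^{30}$ and $\max\{1/n',y\} \ge a^3$. So this blockade has width at least $a^{3C'+30}$, and we are done.

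Otherwise, by \ref{refine} and the induction hypothesis, each $T_i$ includes a set $S_i$ that is $y$-good for $U_i$ and has $\mu(S_i) \ge (2n)^{-C}z^3$. For all $i<j$ such that $S_i$ is not anti-complete to $S_j$, choose $v_{ij} \in S_i$ with a neighbor in $S_j$. Then $v_{ij}$ is $y$-dense to $S_j$. Let $S_j'$ consist of the vertices of $S_j$ that are adjacent to all the chosen $v_{ij}$ with $i<j$. We have $\mu(S_j') \ge (1-ny)\mu(S_j) \ge \mu(S_j)/2$. Whenever $v_{ij}$ is defined, each vertex of $S_j'$ has a neighbor in $S_i$, and so is $y$-dense to $S_i$ and $x$-dense to $S_i'$. Therefore $(S_1',\dots,S_n')$ is $x$-pure. Its width is at least $n^{-2C-31}$, and so $X$ is $(2,x,C_\ell)$-divisible.
\end{proof}

We can now prove the main result of this section.

\begin{theorem} \label{blockade}
There exists $C \ge 1$ such that for all integers $k \ge 2$, every set $X$ with $\mu(X) \ge k^C$ includes a blockade of length $k$ and width at least $k^{-C}\mu(X)$ that is anti-complete or $k^{-3}$-dense.
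\end{theorem}
\begin{proof}
Any set $Y$ with $\mu(Y) \ge 3$ has a partition into sets $A,B$ with $\mu(A),\mu(B) \ge \mu(Y)/3$: take $B$ minimal with $\mu(B) \geq \mu(Y)/3$. Apply \ref{good} with $\ell=5$ to $B$ and $A$. If it gives a good set $S$, form a blockade $(S,A')$ with $\mu(A') \geq \mu(A)/2$ as in the proof of \ref{good}. In either outcome, $Y$ is $(2,x,C_5+3)$-divisible, and this holds for all $x \in (0,1/2]$.

Let $b$ be as in \ref{EH}, and let $C$ be large. By \ref{refine}, $X$ includes a $k^{-b}$-pure blockade of length at least $k^b$ and width at least $k^{-C}\mu(X)$. Let $J$ be the graph on its blocks in which two blocks are adjacent if they are not anti-complete. Since $6k^{-b}<1$, we can choose vertices from any seven blocks, working from the last block to the first, so that their adjacency agrees with $J$. Hence $J$ is $P_7$-free. By \ref{EH}, $J$ has a clique or a stable set of size $k$, and the corresponding blocks form the required blockade.
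\end{proof}

\section{Shallow vertices} \label{section:shallow}

The goal of this section is to show that a clique of vertices shallow on $X$ can be joined, with little loss, to any clique in a large part of $X$. The idea is to give each vertex of the clique a supply of colors, to be spent on homogeneous sets in which it has non-neighbors. (Organizing a coloring by non-neighbors in a clique goes back to Wagon \cite{Wagon}.)

Throughout the section, $z>0$, $n \ge 2$ is an integer, and {\em $X$ is a non-empty set that does not include $n$ pairwise complete sets $A_1,\dots,A_n$ with $\mu(A_i) \ge z$ for all $i$}. Call a set {\em fine} if $\mu(A) \le z$ for each of its anti-components $A$. Every fine set $Y \subseteq X$ has $\mu(Y)<2nz$. Indeed, otherwise we could greedily form $n$ disjoint unions $A_i$ of its anti-components with $z \le \mu(A_i)<2z$.

\begin{theorem} \label{parts}
Let $F$ be a set of vertices that are shallow on $X$, and let $\sigma$ be a probability distribution on $F$. For $S \subseteq X$, let $h(S)$ be the probability that $S$ includes a fine component of $X \sm N(v)$, when $v$ is chosen according to $\sigma$. Then there is a family $\mathcal{P}$ of disjoint homogeneous sets in $X$ such that:
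\begin{itemize}
\item[(a)] for all $v \in F$, each fine component of $X \sm N(v)$ lies in a member of $\mathcal{P}$;
\item[(b)] for each clique $Q$, the sum of $\mu(S)$ over the members $S$ that meet $Q$ is less than $2nz$;
\item[(c)] for each $c>0$, the union $R$ of the members $S$ with $\mu(S) \le c\,h(S)$ has $\mu(R) \le c+|F|$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\mathcal{D}$ consist of the inclusion-wise maximal sets among all fine components of the sets $X \sm N(v)$, $v \in F$. By \ref{shallow}, these are connected homogeneous sets in $X$. For each component of the intersection graph of $\mathcal{D}$, put the union of its members into $\mathcal{P}$. Then the members of $\mathcal{P}$ are disjoint and homogeneous in $X$, and (a) holds.

Let $D \in \mathcal{D}$, and let $D^+$ consist of $D$ and the vertices of $X$ complete to $D$. Every $D' \in \mathcal{D}$ that meets $D^+$ lies in $D^+$. For $D' \neq D$, this follows from \ref{overlap} if $D'$ meets $D$, and otherwise from the fact that $D$ and $D'$ are complete or anti-complete. Hence the member of $\mathcal{P}$ that includes $D$ lies in $D^+$. It follows that each anti-component of a member of $\mathcal{P}$ is an anti-component of a member of $\mathcal{D}$, and so all members of $\mathcal{P}$ are fine. Those that meet a clique are pairwise complete, and so their union is fine as well. This gives (b).

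For (c), give each $v \in F$ its own set of $\lceil c\,\sigma(v) \rceil$ colors. Make these available to the members of $\mathcal{P}$ that include a fine component of $X \sm N(v)$. Two such members are not complete, and hence are anti-complete. A member $S$ with $\mu(S) \le c\,h(S)$ has at least $\mu(S)$ colors available. We color it with them, fractionally if $\mu=\chi^*$. Together, these colorings give one of $R$ with at most $c+|F|$ colors.
\end{proof}

\begin{theorem} \label{join}
Let $K$ be a clique of vertices shallow on $X$, with $\mu(X) \ge 6|K|$. Suppose that each vertex of $X$ has at most $\Delta$ non-neighbors in $K$. Then there is a set $X' \subseteq X$ with $\mu(X') \ge \mu(X)/2$ such that for every clique $Q \subseteq X'$, at most
\[ \frac{6nz}{\mu(X)}\,|K|+n\Delta \]
vertices of $K$ have a non-neighbor in $Q$. The term $n\Delta$ may be omitted if $\mu(X \sm N(v)) \le z$ for all $v \in K$.
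\end{theorem}
\begin{proof}
We may assume that $K \ne \emptyset$. Apply \ref{parts} with the uniform distribution on $K$ and with $c=\mu(X)/3$, and put $X'=X \sm R$. Then $\mu(X') \ge \mu(X)/2$. Let $Q \subseteq X'$ be a clique. If $v \in K$ has a non-neighbor in $Q$, let $D_v$ be the component of $X \sm N(v)$ that meets $Q$. Every $S \in \mathcal{P}$ that meets $Q$ has $h(S)<\mu(S)/c$. So by \ref{parts}, $D_v$ is fine for at most $2nz|K|/c$ vertices $v$. This accounts for the first term, and proves the last assertion.

Let $L$ be the set of those $v$ for which $D_v$ is not fine, and suppose that $|L|>n\Delta$. For $i=1,\dots,n$ in turn, choose $v \in L$ so that $D_i=D_v$ is inclusion-wise minimal. Choose an anti-component $A_i$ of $D_i$ with $\mu(A_i)>z$ and a vertex $a_i \in A_i$, and delete the non-neighbors of $a_i$ from $L$.

Let $i<j$. Since $a_i \notin D_j$ and $D_i$ was minimal, neither of $D_i,D_j$ includes the other. Hence $D_i \sm D_j$ is complete to $D_j$: by \ref{overlap} if they intersect, and because both meet $Q$ if they do not. Now $A_i$ is an anti-component of $D_i$ that meets $D_i \sm D_j$, and so it lies in $D_i \sm D_j$. Thus $A_1,\dots,A_n$ are pairwise complete, contrary to our assumption on $X$.
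\end{proof}

\section{Tight sets} \label{section:tight}

We now define the parameters mentioned in the introduction. Let $1 \le j \le 6$. The {\em shadow} of a $j$-arm $u-p_1-\dots-p_j$ is the set of vertices equal or adjacent to one of $p_1,\dots,p_j$. A {\em $j$-shadow of $u$} is either the shadow of a $j$-arm at $u$ (anywhere in $G$), or the set $V_G$. For $X \ne \emptyset$, put
\[ \omega_j(X)=\max_{u \in X}\ \min\{\omega(X \cap H) : H \text{ is a $j$-shadow of } u\}. \]
Each $\omega_j$ is monotone, $1 \le \omega_j(X) \le \omega(X)$, and $\omega_6=\omega$. We write $\Phi(X)=\omega_1(X)\cdots\omega_6(X)$.

When a set $W$ is understood, we write $m(X)=\mu(X)/\mu(W)$ for $X \subseteq W$. Given $\gamma>0$, we say that $W$ is {\em $\gamma$-tight} (for $\mu$) provided that:
\begin{itemize}
\item $\omega(W) \ge 2$ and $\mu(W) \ge \omega(W)^{1/\gamma}$;
\item $\omega_j(X) \ge m(X)^\gamma\,\omega_j(W)$ for all non-empty $X \subseteq W$ and all $j$.
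\end{itemize}
We will see in section \ref{section:main} that a counterexample to \ref{main-intro} leads to a tight set. The next statement is immediate from the definition.

\begin{theorem} \label{large}
For each $\delta>0$, the following holds for all sufficiently small $\gamma$. If $W$ is $\gamma$-tight, then every $X \subseteq W$ with $m(X) \ge \delta$ satisfies $\mu(X) \ge 6\omega(W)$, and $\omega_j(X) \ge (1-2^{-14})\omega_j(W)$ for all $j$. In particular, no two such sets are complete.
\end{theorem}

The main result of this section says that a tight set has a large subset with no large anti-complete pair. The maximal family used in its proof is in the spirit of the decomposition along anti-complete pairs in \cite{NguyenP5}.

\begin{theorem} \label{no-pair}
For each $\beta \in (0,1/4]$, there exists $\delta>0$ such that the following holds for all sufficiently small $\gamma$. Every $\gamma$-tight set $W$ includes a set $Z$ with $m(Z) \ge \delta$ in which there are no anti-complete sets $A,B$ with $\mu(A),\mu(B) \ge \beta\mu(Z)$.
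\end{theorem}
\begin{proof}
Put $\varepsilon=1/50$, $\tau=\beta^3/96$, and $\delta=\varepsilon^2\tau$, and let $\gamma$ be as in \ref{large}. Suppose for a contradiction that every $Z \subseteq W$ with $m(Z) \ge \delta$ includes such sets $A,B$; we call them {\em halves} of $Z$. We proceed through three claims.

(1) {\em There are a set $X \subseteq W$ with $m(X) \ge \beta/12$ and a family $\mathcal{A}$ of pairwise anti-complete sets $S \subseteq W \sm X$ with $m(S) \ge \beta^2/24$, such that each vertex of $X$ is $(\beta/2)$-dense to some member of $\mathcal{A}$.}

In proving (1), we say ``prime'' for ``$(\beta/2)$-prime.'' Suppose first that some $Z \subseteq W$ with $m(Z) \ge \beta/6$ has no prime subset $S$ with $m(S) \ge m(Z)/2$. Start with $Y=Z$, and repeat the following while $m(Y) \ge m(Z)/2$. Take a minimal homogeneous set $H$ in $Y$ with $m(H) \ge m(Z)/2$. As $H$ is not prime, there is a homogeneous set $S$ in $Y$ with $\beta m(Z)/4<m(S)<m(Z)/2$. Put $S$ into $\mathcal{A}$, put the vertices of $Y$ that are complete to $S$ into $X$, and delete both from $Y$. At the end, $Y$ and the members of $\mathcal{A}$ are pairwise anti-complete. Hence $m(Z \sm X)<m(Z)/2$, and (1) holds.

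So assume that every $Z \subseteq W$ with $m(Z) \ge \beta/6$ has a prime subset $S$ with $m(S) \ge \beta/12$. Let $\mathcal{A}$ be a family of pairwise anti-complete prime sets $S \subseteq W$ with $m(S) \ge \beta/12$, with as many members as possible. For $S \in \mathcal{A}$, let $E_S$ be the set of vertices of $W$ that lie outside, and are anti-complete to, all the other members. Then $m(E_S)<1/6$, since otherwise we could replace $S$ by two prime sets, one in each half of $E_S$.

Let $X$ be the set of vertices of $W \sm \bigcup\mathcal{A}$ that are $(\beta/2)$-dense to some member of $\mathcal{A}$. By \ref{shallow}, each vertex of $W \sm X$ lies in one of the following three sets:
\begin{itemize}
\item $\bigcup\mathcal{A}$;
\item the set of vertices of $W$ anti-complete to $\bigcup\mathcal{A}$;
\item $\bigcup_{S \in \mathcal{A}} E_S'$, where $E_S'$ is the set of vertices of $E_S \sm S$ that are not shallow on $S$.
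\end{itemize}
The sets $E_S'$ are pairwise anti-complete, because an edge between two of them, together with two $3$-arms, would give an induced $P_8$. So each of the three sets has $m<1/6$, and $m(X)>1/2$. This proves (1).

(2) {\em There are a set $U \subseteq W$ with $m(U) \ge \tau$ and a family $\mathcal{S}$ of sets $S \subseteq W \sm U$ with $m(S) \ge \varepsilon\tau$, such that each member of $\mathcal{S}$ is $\varepsilon$-good for $U$, and each vertex of $U$ is shallow on every member and has a neighbor in some member.}

Choose halves $S',S''$ of each $S \in \mathcal{A}$. The union of the sets $S'$ is anti-complete to the union of the sets $S''$. By \ref{shallow}, there is a set $X' \subseteq X$ with $m(X') \ge \beta/24$ whose vertices are all shallow on the same one of these two unions, say $Y$. By (1), each $x \in X'$ has $m(N(x) \cap Y) \ge (\beta/2)(\beta^2/24)=2\tau$. If each set $N(x) \cap Y$ includes a set $S$ with $m(S) \ge \tau$ that is $\varepsilon$-good for $X'$, then (2) holds with $U=X'$.

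We may therefore fix $Z \subseteq Y$ with $m(Z) \ge 2\tau$ that has the following property:
\begin{itemize}
\item[$(*)$] for every $S \subseteq Z$ with $m(S) \ge \tau$, there is a vertex $x \in X'$ with a neighbor in $S$ such that some component $D$ of $S \sm N(x)$ has $m(D)>\varepsilon\tau$.
\end{itemize}
Call $S$ an {\em atom} if it is minimal among the homogeneous sets in $Z$ with $m(S) \ge \varepsilon\tau$. By $(*)$ and \ref{shallow}, every atom $S$ has $m(S)<\tau$. Let $\mathcal{S}$ be a maximal family of disjoint atoms. By \ref{large}, its members are pairwise anti-complete. Let $U$ be the set of vertices of $Z$ that are complete to some member, and let $Z_0$ be the set of vertices of $Z$ that are anti-complete to $\bigcup\mathcal{S}$.

Suppose that $m(Z_0) \ge \tau$. Apply $(*)$ to a component $Z_1$ of $Z_0$ with $m(Z_1) \ge \tau$, obtaining $x$ and $D$. As $Z_1$ is connected, some $v \in Z_1 \cap N(x)$ has a neighbor in $D$. The component of $Z \sm N(x)$ that includes $D$ is homogeneous in $Z$, and so it includes an atom and $v$ is complete to it. This atom meets $\bigcup\mathcal{S}$, which is impossible since $v \in Z_0$. Thus $m(Z_0)<\tau$. It follows that $m(Z \sm U)<\tau$, and so $m(U) \ge \tau$. No vertex of $U$ is mixed on a member of $\mathcal{S}$, and so (2) holds.

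Write $w_j=\omega_j(W)$ for $1 \le j \le 6$, and $w_0=0$. For each $u \in W$, fix a $j$-shadow $H_j(u)$ of $u$ with $\omega(W \cap H_j(u)) \le w_j$. Say that $x \in U$ is {\em $j$-captured} if $x \in H_j(u)$ for every neighbor $u$ of $x$ in $\bigcup\mathcal{S}$. All vertices of $U$ are $6$-captured, since $H_6(u)=V_G$. Let $U_j$ be the set of vertices of $U$ that are $j$-captured but not $i$-captured for any $i<j$. Fix $j$ with $m(U_j) \ge \tau/6$.

(3) {\em If $S \in \mathcal{S}$, and $K \subseteq U_j$ is a clique of vertices with neighbors in $S$, then $|K| \le 2^{-13}w_j$.}

The vertices of $K$ are shallow on $S$ and $\varepsilon$-dense to it. By \ref{large}, we may apply \ref{join} to $S$ with $n=2$ and $z=\varepsilon\mu(S)$. We obtain $S^* \subseteq S$ with $m(S^*) \ge \delta$ such that for each clique in $S^*$, at most $12\varepsilon|K| \le |K|/4$ vertices of $K$ have a non-neighbor in it. By \ref{large} and the definition of $\omega_j(S^*)$, there are a vertex $u \in S^*$ and a clique $Q \subseteq S^* \cap H_j(u)$ with $|Q| \ge (1-2^{-14})w_j$. At least half of the vertices of $K$ are both complete to $Q$ and adjacent to $u$. These lie in $H_j(u)$, because they are $j$-captured. Hence $|Q|+|K|/2 \le w_j$, and (3) follows.

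Let $i \le j$ be the largest positive index with $w_{i-1} \le w_i/4$. Then $w_j \le 2^{10}w_i$. Consider any $x \in U_j$. If $i=1$, let $u$ be a neighbor of $x$ in $\bigcup\mathcal{S}$, so that $x-u$ is a $1$-arm at $x$. If $i>1$, then $x$ is not $(i-1)$-captured, and so it has a neighbor $u \in \bigcup\mathcal{S}$ with $x \notin H_{i-1}(u)$. In this case, $H_{i-1}(u)$ is the shadow of an arm $u-p_1-\dots-p_{i-1}$, and $x-u-p_1-\dots-p_{i-1}$ is an $i$-arm at $x$. In both cases, (3) shows that the shadow $H$ of this arm at $x$ satisfies
\[ \omega(U_j \cap H) \le \omega(U_j \cap N(u))+w_{i-1} \le 2^{-13}w_j+w_i/4<w_i/2. \]
Therefore $\omega_i(U_j)<w_i/2$. Since $m(U_j) \ge \delta$, this contradicts \ref{large}.
\end{proof}

We end the section with a consequence that is needed in \ref{integral}.

\begin{theorem} \label{prime}
For each $\varepsilon \in (0,1/2]$, there exists $\delta>0$ such that for all sufficiently small $\gamma$, every $\gamma$-tight set $W$ includes an $\varepsilon$-prime set $T$ with $m(T) \ge \delta$.
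\end{theorem}
\begin{proof}
Let $Z$ be given by \ref{no-pair} with $\beta=\varepsilon/2$. Let $T$ be a minimal homogeneous set in $Z$ with $\mu(T) \ge \beta\mu(Z)$. The set of vertices of $Z$ anti-complete to $T$ has $\mu<\beta\mu(Z)$. By \ref{large}, so does the set of those complete to $T$. Hence $\mu(T) \ge \mu(Z)/2$, and by minimality, $T$ is $\varepsilon$-prime.
\end{proof}

\section{Dense blockades in tight sets} \label{section:dense}

We first find, in any tight set, a long dense blockade whose blocks are rich in anti-complete blockades. This step is an instance of iterative sparsification \cite{NSS4}. We then use the blockade to reach a contradiction, first for $\chi^*$ (see \ref{fractional}), and then, under a further hypothesis, for $\chi$ (see \ref{integral}).

\begin{theorem} \label{dense}
There exists $E \geq 1$ such that the following holds for all sufficiently small $\gamma$. Every $\gamma$-tight set $W$ includes a $k^{-3}$-dense blockade $(B_1,\dots,B_k)$, where $2^{100} \le k \le \omega(W)$, such that for all $i$, every $A \subseteq B_i$ with $\mu(A) \ge \mu(B_i)/2$ includes an anti-complete blockade of length $k$ and width at least $k^{-E}\mu(W)$.
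\end{theorem}
\begin{proof}
Let $C$ be as in \ref{blockade}, and put $k_0=2^{100}$ and $D=2C+1$. Let $\delta$ and $Z$ be given by \ref{no-pair} with $\beta=k_0^{-C}$. If $\gamma$ is small, then $\mu(Z) \ge \max\{k_0^C,\omega(W)^{2D}\}$. By \ref{blockade} and the choice of $Z$, there is a $k^{-3}$-dense blockade in $Z$ of length $k$ and width at least $k^{-D}\mu(Z)$ when $k=k_0$. Take such a blockade $(B_1,\dots,B_k)$ with $k$ as large as possible. Choosing pairwise adjacent vertices from $B_k,\dots,B_1$ in turn, we see that $k \le \omega(W)$.

If $A$ is as in the statement, then $\mu(A) \ge k^{-D-1}\mu(Z) \ge k^{2C}$. Applying \ref{blockade} to $A$ and $k^2$, we obtain a blockade of length $k^2$ and width at least $k^{-2D}\mu(Z)$. By the maximality of $k$, it is anti-complete. So we may take $E=2D+\log_2(1/\delta)$.
\end{proof}

\begin{theorem} \label{fractional}
If $\gamma$ is sufficiently small, then no set is $\gamma$-tight for $\chi^*$.
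\end{theorem}
\begin{proof}
Let $\mu=\chi^*$, and suppose that $W$ is $\gamma$-tight. Put $w=\omega(W)$, and let $(B_1,\dots,B_k)$ be as in \ref{dense}. We may assume that $\gamma(E+1) \le 1/100$. Then every $X \subseteq W$ with $m(X) \ge k^{-E-1}$ has $\omega(X) \ge k^{-1/100}w$ and $\mu(X) \ge 6w$. In particular, with $n=\lceil k^{1/10} \rceil$, no $n$ such sets are pairwise complete.

Let $K$ be a non-empty clique in $B_{i+1} \cup \dots \cup B_k$. We show that $B_i \cup \dots \cup B_k$ includes a clique of size at least $|K|+k^{-1/2}w$. Doing this for $i=k-1,\dots,1$ produces a clique of size greater than $w$, which is impossible.

Let $B^*$ be the set of vertices of $B_i$ with more than $|K|/k$ non-neighbors in $K$. Add up optimal fractional colorings of the sets $B_i \sm N(v)$, $v \in K$, and multiply by $k/|K|$. The result is a fractional coloring of $B^*$, and so $\mu(B^*) \le k^{-2}\mu(B_i)$. Hence $B_i \sm B^*$ includes $k$ pairwise anti-complete sets $T$ with $m(T) \ge k^{-E}$. By \ref{shallow}, we may choose one of them, $T$, on which all but at most $|K|/k$ vertices of $K$ are shallow.

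Apply \ref{join} to these vertices and $T$, with $z=\mu(T)/k$ and $\Delta=|K|/k$. The subset of $T$ that it provides includes a clique $Q$ of size at least $k^{-1/100}w$. In all, at most $(1+6n+n)|K|/k$ vertices of $K$ have a non-neighbor in $Q$. The others, together with $Q$, form a clique of size at least
\[ |K|+(k^{-1/100}-8n/k)w \ge |K|+k^{-1/2}w. \qedhere \]
\end{proof}

The bound on $\mu(B^*)$ is the only step above that needs $\mu=\chi^*$. For $\mu=\chi$, we argue with the stable sets of a fractional coloring in place of the vertices of a clique.

\begin{theorem} \label{integral}
Let $\mu=\chi$, and let $\gamma$ be sufficiently small. Then no $\gamma$-tight set $W$ satisfies both of the following:
\begin{itemize}
\item $\chi(W) \ge (\omega(W)\chi^*(W))^{1/\gamma}$;
\item $\chi^*(X) \ge m(X)^\gamma\chi^*(W)$ for all $X \subseteq W$.
\end{itemize}
\end{theorem}
\begin{proof}
Suppose that $W$ is such a set. Put $f=\chi^*(W)$, and let $(B_1,\dots,B_k)$ be as in \ref{dense}, so that $2^{100} \le k \le \omega(W) \le f$. Let $\delta$ be given by \ref{prime} for $\varepsilon=10^{-4}$. We take $\gamma$ so small that \ref{prime} applies to $8\gamma$-tight sets, and
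\[ 8E\gamma \le 1/100, \qquad (\varepsilon\delta)^{8\gamma}>1/2, \qquad \delta\, 2^{1/\gamma-2} \ge 10. \]

There is a probability distribution $\lambda$ on the stable subsets of $W$ under which each vertex of $W$ is covered with probability exactly $1/f$. Given a family $\Omega$ of stable subsets of $W$, the {\em share} of a vertex $u$ in $\Omega$ is $f\cdot\lambda(\{I \in \Omega : u \in I\})$. Let $\rho(X,\Omega) \le 1$ be the least share of a vertex of $X \neq \emptyset$ in $\Omega$. If this is positive, then $\chi^*(X) \le f\lambda(\Omega)/\rho(X,\Omega)$, and so
\begin{equation} \label{share}
m(X)^\gamma \le \lambda(\Omega)/\rho(X,\Omega).
\end{equation}

We run a process with rounds $i=k,k-1,\dots,2$. At the start of round $i$, we have a set $R \subseteq B_1 \cup \dots \cup B_i$ and a family $\Omega$ such that:
\begin{itemize}
\item $\chi(R \cap B_j) \ge (1-(k-i)/k^2)\chi(B_j)$ for all $j \le i$;
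\item $\rho(R,\Omega) \ge 1-(k-i)/(2k)$.
\end{itemize}
Initially, $R$ is the union of all the blocks, and $\Omega$ contains all stable subsets of $W$. We will show that each round lowers $\lambda(\Omega)$ by more than $k^{-1/2}$. As there are $k-1$ rounds, this is a contradiction.

{\em Choosing prime sets.} For non-empty $X \subseteq R$, let $\pi(X)$ be the minimum of $\lambda(\Omega')/\rho(X,\Omega')^2$ over all $\Omega' \subseteq \Omega$ with $\rho(X,\Omega')>0$. Then $\pi$ is monotone, and $m(X)^\gamma \le \pi(X) \le 4$.

By \ref{dense}, $R \cap B_i$ includes $k$ pairwise anti-complete sets $A$ with $m(A) \ge k^{-E}$. In each such $A$, choose a non-empty subset $Y$ maximizing $m(Y)^{8\gamma}/(\Phi(Y)\pi(Y))$. We have $\Phi(Y)\pi(Y) \ge m(Y)^{7\gamma}\Phi(W)$ and $\Phi(A)\pi(A) \le 4\Phi(W)$. Comparing $Y$ with $A$ therefore gives
\begin{equation} \label{mass}
m(Y)^\gamma \ge m(A)^{8\gamma}/4 \ge k^{-1/20}.
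\end{equation}
In particular, $\chi(Y) \ge f^{1/\gamma}$. Since $\pi$ and the $\omega_j$ are monotone, the choice of $Y$ implies that $Y$ is $8\gamma$-tight, and that
\begin{equation} \label{pi}
\pi(S) \ge (\chi(S)/\chi(Y))^{8\gamma}\,\pi(Y) \quad\text{for all non-empty } S \subseteq Y.
\end{equation}
By \ref{prime}, $Y$ includes an $\varepsilon$-prime set $T$ with $\chi(T) \ge \delta\chi(Y) \ge 10f^2$. We mark one vertex in each of the $k$ sets $T$ obtained in this way.

{\em Updating $R$ and $\Omega$.} Let $R^+$ be the set of vertices of $R \sm B_i$ that are adjacent to all $k$ marked vertices. Build $F \subseteq R^+$ greedily, starting from the empty set: while some vertex of $R^+$ has share greater than $1/(2k)$ in $\{I \in \Omega : I \cap F=\emptyset\}$, add it to $F$. Each addition lowers the probability of this family by more than $1/(2kf)$, and so $|F| \le 2kf \le 2f^2$. Let $\Omega^+$ consist of the members of $\Omega$ that meet $F$. Since the blockade is $k^{-3}$-dense, $R^+$ and $\Omega^+$ satisfy the conditions for the next round.

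{\em The decrease in $\lambda(\Omega)$.} Suppose that $\lambda(\Omega \sm \Omega^+) \le k^{-1/2}$. For each $I \in \Omega^+$, choose $v_I \in I \cap F$. By \ref{shallow}, $v_I$ is shallow on all but at most one of the $k$ sets $T$. So we may fix $T$, and the corresponding $Y$, such that the family
\[ \Omega^*=(\Omega \sm \Omega^+) \cup \{I \in \Omega^+ : v_I \text{ is not shallow on } T\} \]
has $\lambda(\Omega^*) \le 2k^{-1/2}$.

Let $\Omega_Y$ attain the minimum in the definition of $\pi(Y)$, and put $\rho=\rho(Y,\Omega_Y)$. By (\ref{share}) and (\ref{mass}), we have $4\rho \ge \pi(Y)\rho \ge k^{-1/20}$. Let $T^*$ be the set of vertices of $T$ with share at least $\rho/2$ in $\Omega^*$. By (\ref{share}) and (\ref{mass}) again,
\[ m(T^*)^\gamma \le 16k^{-9/20}<k^{-1/20}/2 \le (m(T)/2)^\gamma. \]
So $X=T \sm T^*$ has $\chi(X) \ge \chi(T)/2$. Moreover, $\Omega'=\Omega_Y \sm \Omega^*$ has $\rho(X,\Omega') \ge \rho/2$.

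For $I \in \Omega'$, the vertex $v_I$ is shallow on $T$ and adjacent to the marked vertex of $T$. By \ref{shallow}, it is $\varepsilon$-dense to $T$. Put $z=\varepsilon\chi(T)$. Since $Y$ is $8\gamma$-tight and $(\varepsilon\delta)^{8\gamma}>1/2$, no two subsets of $X$ of chromatic number at least $z$ are complete. We may therefore apply \ref{parts} to $X$ with $n=2$, where $\sigma$ is the distribution of $v_I$ when $I$ is drawn from $\lambda$ conditioned on $\Omega'$. All components of the sets $X \sm N(v_I)$, $I \in \Omega'$, are fine. Each vertex of $X$ lies in some $I \in \Omega'$, and is then non-adjacent to $v_I$. Hence the resulting family $\mathcal{P}$ is a partition of $X$.

Let $S \in \mathcal{P}$, and put $s=\chi(S)/\chi(T)$. By \ref{parts}(b), $s \le 4\varepsilon$. Let $\Omega_S$ consist of the members of $\Omega'$ that meet $S$. If $I \in \Omega_S$, then $S$ includes a component of $X \sm N(v_I)$, and so $\lambda(\Omega_S) \le h(S)\lambda(\Omega_Y)$. Also, $\rho(S,\Omega_S) \ge \rho/2$. It follows that $\pi(S) \le 4h(S)\pi(Y)$. By (\ref{pi}), we obtain $4h(S) \ge (\delta s)^{8\gamma} \ge \sqrt{s}/2$. Therefore
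\[ \chi(S)=s\chi(T) \le 8\sqrt{s}\,h(S)\chi(T) \le h(S)\chi(T)/5. \]
As this holds for all $S \in \mathcal{P}$, \ref{parts}(c) gives $\chi(X) \le \chi(T)/5+|F| \le 2\chi(T)/5$. But $\chi(X) \ge \chi(T)/2$, a contradiction.
\end{proof}

\section{The main theorem} \label{section:main}

It remains to combine \ref{fractional} and \ref{integral}. We restate \ref{main-intro} for convenience.

\begin{theorem} \label{main}
There is a constant $d$ such that $\chi(G) \le \omega(G)^d$ for every $P_7$-free graph $G$.
\end{theorem}
\begin{proof}
Fix $\gamma>0$ small enough for both \ref{fractional} and \ref{integral}, and let $G$ be a non-null $P_7$-free graph.

Choose a non-empty set $W$ maximizing $\chi^*(W)^\gamma/\Phi(W)$, and suppose that the maximum exceeds one. Then $\chi^*(W)>\omega(W)^{1/\gamma}$, and in particular $W$ includes an edge. For non-empty $X \subseteq W$, the six ratios $\omega_j(X)/\omega_j(W)$ are at most one, and their product is at least $(\chi^*(X)/\chi^*(W))^\gamma$. So each of them is at least this number. Thus $W$ is $\gamma$-tight for $\chi^*$, contrary to \ref{fractional}. We conclude that
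\[ \chi^*(G) \le \Phi(V_G)^{1/\gamma} \le \omega(G)^{6/\gamma}. \]

Next, choose $W$ maximizing $\chi(W)^\gamma/(\Phi(W)\chi^*(W))$. If this maximum exceeds one, then the same reasoning, now with seven ratios, shows that $W$ is a set of the kind excluded by \ref{integral}. Hence
\[ \chi(G) \le (\Phi(V_G)\chi^*(G))^{1/\gamma} \le \omega(G)^{6/\gamma+6/\gamma^2}. \qedhere \]
\end{proof}

Since $P_6$-free graphs are $P_7$-free, the same bound holds for them. By taking a largest color class, we also obtain the following strengthening of \ref{EH}.

\begin{theorem}
There is a constant $d$ such that every non-null $P_7$-free graph $G$ has a stable set of size at least $|V_G|/\omega(G)^d$.
\end{theorem}

We have not settled the question for $P_t$ with $t \ge 8$. The arguments of section \ref{section:blockades} apply to every $t$, but \ref{shallow}(a) fails for $P_8$-free graphs, and sections \ref{section:tight} and \ref{section:dense} depend on it.

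\end{document}
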